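# Fermi acceleration in generic analytic convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a generic analytic strongly convex billiard whose wall moves periodically in time has trajectories whose energy grows exponentially. This holds in every dimension $d\ge 2$, for oscillations of any amplitude, and on an open and dense set of moving tables. The exponential order of growth is optimal, and slower energy profiles are realized as well.

**Contents**

1. Introduction
2. Main results
3. Proof of Theorem 2.6
4. Generic diameters. Proof of Proposition 3.1
5. Minimal connections. Proof of Lemma 3.2 and Proposition 3.3
6. Compactly supported perturbations and surjectivity. Proof of Proposition 3.4
7. Following a route. Proof of Theorem 2.5
8. The upper bound. Proof of Proposition 2.3

## 1. Introduction

A *time-dependent billiard* describes a point particle that moves freely inside a domain $\Omega_t\subset\mathbb R^d$ and reflects elastically from its moving wall. The particle gains energy when the wall approaches it and loses energy when the wall recedes. One speaks of *Fermi acceleration* when the gains prevail and the energy tends to infinity, although the wall moves periodically. The name goes back to Fermi's work on cosmic rays [Fe], and the first billiard model is due to Ulam [Ul].

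In dimension one the answer depends on the regularity of the motion. For a sufficiently smooth wall, invariant curves bound the energy of every trajectory [Pu, LL]. Piecewise smooth walls can accelerate the particle [DD].

In dimension $d\geq2$ the shape of the table matters as well; see [KMOP] for the general setting. Energy stays bounded in a smoothly breathing circle [KP]. Loskutov, Ryabov and Akinshin [LRA] conjectured that chaos in the frozen billiard produces acceleration. There is much numerical and heuristic evidence that acceleration is the typical behavior [LDS, GRT, Bat].

The main rigorous result for smooth walls is due to Gelfreich and Turaev [GT1, GT2]. They assume that the frozen billiard has, *during the whole period*, two hyperbolic periodic orbits joined by a cycle of transverse heteroclinic orbits. If the ratio of the two lengths is not constant, a particle can gain energy exponentially fast by switching between these orbits. This criterion is well suited to small oscillations of a table that has a horseshoe. Dettmann, Fain and Turaev [DFT] proved acceleration for a small quartic deformation of a pulsating ellipse. For oscillations of finite amplitude, however, periodic orbits bifurcate and intersections lose their transversality. To our knowledge, it was open whether a generic oscillating convex table has even one trajectory of unbounded energy, already for $d=2$ and in the $C^\infty$ topology.

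This paper has two aims:

- to prove that acceleration is generic among all periodically moving strongly convex tables, with no assumption on the amplitude, the dimension or the frozen dynamics;
- to do so in the analytic category, where a perturbation can be localized neither on the wall nor in time.

In informal terms, we prove the following.

**Theorem A.** *For an open and dense set of analytic, time-periodic, strongly convex billiard tables in $\mathbb R^d$, $d\geq 2$, there are trajectories whose energy grows exponentially in time.*

The proof gives more. Every smooth moving table can be brought into this set by adding an arbitrarily small polynomial to its support function. For tables in the set, the logarithm of the speed can follow, up to a bounded error, any sufficiently large function with a small Lipschitz constant. No trajectory of any table gains energy faster than exponentially (Proposition 2.3). Some genericity assumption is necessary, as static tables and breathing circles show. Our theorem concerns the existence of accelerating trajectories; it says nothing about their measure or about ensemble averages.

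The analogous question for geodesic flows with a time-periodic potential was raised by Mather, and was studied in [BT, DLS, GL]. There the unperturbed flow does not depend on time, so a single transverse homoclinic orbit serves for all times. The same is true of the diffusion near the boundary of a static convex body found by Clarke and Turaev [CT].

To deal with the analytic topology we use the key idea of Baldomá, Florio, Leguil and Seara [BFLS], who adapted the methods of Zehnder [Ze] and Genecand [Ge] to static planar billiards. A length-maximizing homoclinic orbit is *one-fibered*: it has a collision point that the rest of the orbit avoids. Perturbations supported near that point control the splitting of the invariant manifolds. This control is the surjectivity of a linear map with finite-dimensional range, so it survives when the perturbations are replaced by polynomials.

We apply this idea to orbits asymptotic to the *diameters* of the frozen tables. These orbits come from a classical variational argument (compare [Ban, Ra]). In [BFLS] the one-fibered property comes from the order structure of Aubry–Mather sets. Here it comes from reversibility, which works in every dimension. (For static tables in higher dimension, $C^2$-generic horseshoes were obtained by other means in [BDLGT].) The acceleration mechanism is the switching of [GT1, GT2]. What is new is that no horseshoe has to survive the period. The diameter carries the particle through the period with no net change of energy, even when it jumps from one position to another. The gain is produced during a short interval of time, which is located by a global variational argument.

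Section 2 states the results and reduces them to a density statement, Theorem 2.6, and a shadowing statement, Theorem 2.5. Section 3 proves Theorem 2.6 from a few propositions, which are established in Sections 4–6. Section 7 proves Theorem 2.5, and Section 8 proves the upper bound.

## 2. Main results

### 2.1. Topology

Fix $d\geq 2$. Let $\mathbb S\subset\mathbb R^d$ be the unit sphere and $\mathbb T=\mathbb R/\mathbb Z$. A *table* is a function $h\in C^\infty(\mathbb S)$ with $\nabla^2h+h\,\mathrm{Id}>0$. It is the support function of a convex body with smooth, positively curved boundary, and every such body arises in this way. The boundary point with outer normal $x$ is
$$\gamma(x)=h(x)x+\nabla h(x).$$

A *moving table* is a function $h\in C^\infty(\mathbb T\times\mathbb S)$ such that each $h_t=h(t,\cdot)$ is a table. We write $\Omega_t$ and $\gamma_t$ for the corresponding body and parametrization, and $\mathcal B$ for the set of moving tables.

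For $r>0$, consider the complex domain
$$\Big\{(t,x)\in\mathbb C/\mathbb Z\times\mathbb C^d:\ |\Im t|<r,\ \ \textstyle\sum_j x_j^2=1,\ \ |\Im x|<r\Big\}.$$
Let $\mathcal B_r$ be the set of moving tables that extend to bounded holomorphic functions on it. This is an open subset of a real Banach space with the supremum norm $\|\cdot\|_r$. By a *polynomial* we mean the restriction to $\mathbb T\times\mathbb S$ of a real polynomial in $\cos2\pi t$, $\sin 2\pi t$ and $x$. For $d=2$ these are the trigonometric polynomials. All of them have finite norm $\|\cdot\|_r$.

### 2.2. Statement of main results

A *trajectory* is a continuous, piecewise affine path $q(t)\in\Omega_t$, $t\geq0$, with velocity $v(t)$, which meets the wall at a discrete set of times. At a collision at $\gamma_t(x)$, the normal velocity of the wall is $u=\partial_th(t,x)$. We require $\langle v^-,x\rangle>u$ and
$$v^+=v^--2\big(\langle v^-,x\rangle-u\big)x. \tag{2.1}$$
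In particular,
$$|v^+|^2=|v^-|^2-4u\big(\langle v^-,x\rangle-u\big). \tag{2.2}$$

**Theorem 2.1.** *There is a set $\mathcal V\subset\mathcal B$ with the following properties.*

1. *$\mathcal V$ is open in the $C^3$ topology and dense in the $C^\infty$ topology. For every $r>0$, the set $\mathcal V\cap\mathcal B_r$ is open and dense in $\mathcal B_r$.*
2. *For every $h\in\mathcal V$ there are $\kappa,C,\varphi_0>0$ such that, for each $\kappa$-Lipschitz function $\varphi\colon[0,\infty)\to[\varphi_0,\infty)$, some trajectory satisfies*
$$\big|\log|v(t)|-\varphi(t)\big|\le C\qquad\text{for all }t\geq0 .$$

**Corollary 2.2.** *Every $h\in\mathcal V$ has trajectories with $|v(t)|\asymp e^{\kappa' t}$ for each $\kappa'\in(0,\kappa]$. It has trajectories with $|v(t)|\asymp(1+t)^\alpha$ for each $\alpha>0$, and trajectories with $\liminf|v|<\limsup|v|=\infty$. Moreover, $\mathcal V$ contains an open and dense subset of the polynomial moving tables, for each norm $\|\cdot\|_r$.*

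The exponential order cannot be improved.

**Proposition 2.3.** *For every $h\in\mathcal B$ there is $C$ such that every trajectory satisfies $|v(t)|\le C(1+|v(0)|)e^{Ct}$.*

We now define $\mathcal V$. Let
$$M=\{(x,\omega)\in\mathbb S\times\mathbb S:\langle x,\omega\rangle<0\}.$$
A point of $M$ records a collision point and an outgoing direction. Let $f_t\colon M\to M$ be the billiard map of the frozen table $h_t$.

A *saddle* over a compact interval $I$ is a continuous family $P(t)$, $t\in I$, of hyperbolic periodic orbits of $f_t$ with constant period. Let $L_P(t)$ be the mean length of the chords of $P(t)$.

**Definition 2.4.** A *route* consists of times $s_0<s_1<\dots<s_m=s_0+1$ and saddles $P_j$ over $[s_{j-1},s_j]$, $1\le j\le m$, such that:

- $P_m(s_m)=P_1(s_0)$;
- for $1\le j<m$, the manifolds $W^{\mathrm u}(P_j(s_j))$ and $W^{\mathrm s}(P_{j+1}(s_j))$ have a point of transverse intersection.

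The *base* of the route is $(s_0,P_1(s_0))$, and its *gain* is
$$\mathcal G=\sum_{j=1}^m\log\frac{L_{P_j}(s_{j-1})}{L_{P_j}(s_j)}=\sum_{j=1}^{m-1}\log\frac{L_{P_{j+1}}(s_j)}{L_{P_j}(s_j)}. \tag{2.3}$$
We let $\mathcal V$ be the set of moving tables that have two routes with the same base, one with positive gain and one with negative gain.

**Theorem 2.5.** *Every $h\in\mathcal V$ satisfies item 2 of Theorem 2.1.*

We shall use the following standard facts of hyperbolic dynamics; see [KH, Chapters 6 and 18]. They hold uniformly in compact families of maps.

- **(H1)** Hyperbolic periodic orbits, and transverse intersections of their invariant manifolds, have unique continuations under $C^1$-small perturbations. In a smooth family the continuations are smooth in the parameters. Orbits on these manifolds converge exponentially fast to the periodic orbits, together with their derivatives in the parameters.
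- **(H2)** The closure of a transverse homoclinic or heteroclinic orbit is a hyperbolic set.
- **(H3)** Let $(z_i)$ be a transverse homoclinic orbit to $P$. Suppose that $n$ is large and that $z_{-n}$ and $z_{n+1}$ are near the same point of $P$. Then a unique periodic orbit of period $2n+1$ follows $z_{-n},\dots,z_n$, with an error exponentially small in $n$. It is hyperbolic and continuous in the parameters. Its unstable and stable manifolds have transverse intersections with the stable and unstable manifolds of $P$, respectively.

The openness of $\mathcal V$ follows at once. A $C^3$-small change of $h$ changes $f_t$ by a $C^1$-small amount on compact sets, uniformly in $t$. By (H1), both routes persist with a common base, and their gains change little.

Density is the content of the next theorem.

**Theorem 2.6.** *Let $h\in\mathcal B$, $r>0$ and $\epsilon>0$. There is a polynomial $\lambda$ with $\|\lambda\|_r<\epsilon$ such that $h+\lambda\in\mathcal V$.*

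By the Cauchy estimates, such perturbations are also small in the $C^\infty$ topology. Hence Theorems 2.5 and 2.6 imply Theorem 2.1. Corollary 2.2 follows from Theorem 2.6 and suitable choices of $\varphi$.

## 3. Proof of Theorem 2.6

We make finitely many perturbations. Each is taken in a finite-dimensional space of polynomials, and its size is chosen after that space. Thus "small" may be understood in the norm $\|\cdot\|_r$.

### 3.1. Preliminaries

Consider a frozen table $h$, and put $\tau(x,x')=|\gamma(x')-\gamma(x)|$. Given a sequence $\mathbf x=(x_i)_{i\in\mathbb Z}$ in $\mathbb S$ with $x_i\ne x_{i+1}$, let $\omega_i$ be the unit vector pointing from $\gamma(x_i)$ to $\gamma(x_{i+1})$. The sequence is a billiard orbit if and only if it is critical for the formal sum $\sum\tau(x_i,x_{i+1})$. Equivalently,
$$\omega_{i-1}-\omega_i=c_ix_i,\qquad c_i=2|\langle x_i,\omega_i\rangle|>0. \tag{3.1}$$

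A chord is transverse to the wall at both ends, so the mixed derivative $\partial_1\partial_2\tau$ is invertible off the diagonal. Solutions of the linearization of (3.1) are called *Jacobi fields*. They correspond to orbits of the derivative of the billiard map. An orbit, or a Jacobi field along it, is determined by two consecutive entries.

Adding $\lambda$ to $h$ adds $\gamma_\lambda(x)=\lambda(x)x+\nabla\lambda(x)$ to $\gamma(x)$. The corresponding first variation of the length is
$$\sum_i\langle\gamma_\lambda(x_i),\omega_{i-1}-\omega_i\rangle,\qquad\text{which on an orbit equals}\quad\sum_ic_i\lambda(x_i). \tag{3.2}$$

Define the width, the diameter and the set of diametral directions by
$$w(x)=h(x)+h(-x),\qquad D=\max w,\qquad Z=\{x:w(x)=D\}.$$
We have $\gamma(a)-\gamma(-a)=w(a)a+\nabla w(a)$. Hence each antipodal pair $\pm a\in Z$ gives an orbit of period two with chord length $D$, which we call a *diameter*.

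The table is *good* if $Z$ consists of one or two antipodal pairs, all of them nondegenerate maxima of $w$. For a moving table we write $w(t,x)$, $D(t)$ and $Z_t$.

### 3.2. First perturbation: nondegenerate diameters

A moving table is *regular* if every $h_t$ is good and
$$\partial_tw(t,a)\neq\partial_tw(t,b)\qquad\text{whenever }Z_t=\{\pm a,\pm b\},\ b\neq\pm a. \tag{3.3}$$

**Proposition 3.1.** *Every $h\in\mathcal B$ can be made regular by adding an arbitrarily small polynomial of bounded degree.*

The proof is in Section 4. From now on $h$ is regular.

Let $\Sigma\subset\mathbb T$ be the set of times with two diameters. It is closed, because nondegenerate maxima cannot merge. Near $s\in\Sigma$ the two maxima continue smoothly, and by (3.3) the difference of their values has a simple zero at $s$. Hence $\Sigma$ is finite. At each $s\in\Sigma$ the diameter jumps from one pair to the other, and elsewhere it moves smoothly.

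**Lemma 3.2.** *For a good table, let $\mathcal Z=\{(a,-a):a\in Z\}$. There is $C>0$ such that*
$$C^{-1}\operatorname{dist}\big((x,x'),\mathcal Z\big)^2\le D-\tau(x,x')\le C\operatorname{dist}\big((x,x'),\mathcal Z\big)^2. \tag{3.4}$$
*Moreover, the diameters are hyperbolic periodic orbits.*

### 3.3. Existence of one-fibered connections

For a good table, define the *action* of a sequence in $\mathbb S$ by
$$\mathcal A(\mathbf x)=\sum_{i\in\mathbb Z}\big(D-\tau(x_i,x_{i+1})\big)\in[0,\infty].$$
If the action is finite, then by (3.4) the points $(-1)^ix_i$ converge to limits $a_\pm\in Z$ as $i\to\pm\infty$.

We define an equivalence relation on $Z$. If there is one diameter, $a\sim b$ means $a=b$. If there are two, it means $a=\pm b$. A *connection* is a sequence of finite action with $a_-\not\sim a_+$. It is *minimal* if it has the least action among all connections.

With two diameters, a connection leads from one to the other. With one diameter, it returns to that diameter with the two endpoints interchanged.

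**Proposition 3.3.**

1. *Every good table has a minimal connection. If there are two diameters, we may prescribe the one at which it starts.*
2. *If $h$ is regular and $\Sigma=\emptyset$, then $\mathcal A_t(\mathbf x)/D(t)$ attains its infimum over all times $t$ and all connections $\mathbf x$ of $h_t$.*
3. *A minimal connection is a billiard orbit, and its points $x_i$ are pairwise distinct.*

Lemma 3.2 and Proposition 3.3 are proved in Section 5.

### 3.4. Analytic perturbation: transversality of the invariant manifolds

**Proposition 3.4.** *Let $\mathbf x$ be a minimal connection of a good table $h$. There is a finite-dimensional space $E$ of polynomials in $x$, whose $2$-jets vanish on $Z$, and there is a sequence $\lambda_n\to0$ in $E$ with the following property. The table $h+\lambda_n$ has a transverse homoclinic or heteroclinic orbit $\mathbf x^n$ with the same limits $a_\pm$ as $\mathbf x$, and $\sum_i|x^n_i-x_i|^2\to0$.*

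These perturbations leave the diameters, their lengths and their linearized dynamics unchanged. The proof is in Section 6.

### 3.5. Tables whose diameter jumps

Suppose that $\Sigma\ne\emptyset$. Choose $s_0\notin\Sigma$, and let $s_1<\dots<s_{m-1}$ be the points of $\Sigma$ in $(s_0,s_0+1)$. Put $s_m=s_0+1$. The diameter defines a saddle $P_j$ over each interval $[s_{j-1},s_j]$, and $P_m(s_m)=P_1(s_0)$. For $1\le j<m$, the function $\log(L_{P_{j+1}}/L_{P_j})$ has a simple zero at $s_j$.

For each such $j$, take a minimal connection of $h_{s_j}$ from $P_j(s_j)$ to $P_{j+1}(s_j)$. Let $\lambda^{j}$ be a small polynomial given by Proposition 3.4. Fix trigonometric polynomials $\chi_j(t)$ with $\chi_j(s_i)=\delta_{ij}$ for $1\le i,j<m$, and replace $h$ by
$$h+\sum_{j=1}^{m-1}\chi_j(t)\lambda^j(x).$$

The saddles persist. At time $s_j$ the orbits $P_j(s_j)$ and $P_{j+1}(s_j)$ are unchanged, and they are now joined by a transverse heteroclinic orbit. We have obtained a route, and its gain is zero by (2.3).

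The function $\log(L_{P_2}/L_{P_1})$ still has a simple zero at $s_1$. By (H1), the transverse orbit at time $s_1$ persists for nearby times. Moving $s_1$ slightly to the left or to the right gives two routes with the same base and gains of opposite signs. The perturbed table therefore belongs to $\mathcal V$.

### 3.6. Tables with a single diameter. End of the proof of Theorem 2.6

Suppose that $\Sigma=\emptyset$. The diameter is then a saddle $P$ defined for all times, with $P(t+1)=P(t)$ and $L_P=D$. This saddle persists under the perturbations below. We keep the name $P$, and we write $L=L_P$.

Let $(t_0,\mathbf x)$ be a minimizer given by item 2 of Proposition 3.3, and write $Z_{t_0}=\{\pm a\}$. Then $\mathbf x$ is a minimal connection of $h_{t_0}$. In particular it is a homoclinic orbit to $P(t_0)$, and it converges exponentially.

*Step 1: a first variation formula.* For any homoclinic orbit $\mathbf y$ to $P(t_0)$, put
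$$g(\mathbf y)=\sum_i\partial_t\Big(\frac{\tau_t(y_i,y_{i+1})}{L(t)}\Big)\Big|_{t=t_0},$$
where the points $y_i$ are held fixed. The summand vanishes at $(\pm a,\mp a)$, because $\partial_t\tau_t(a,-a)=\partial_tw(t,a)=\dot L(t)$ at $t_0$. So the series converges absolutely.

Let $\mathbf y(t)$ be a smooth family of sequences with $\mathbf y(t_0)=\mathbf y$, converging exponentially to $P(t)$ together with the derivatives in $t$. Put
$$G(t)=\sum_i\Big(\frac{\tau_t(y_i(t),y_{i+1}(t))}{L(t)}-1\Big). \tag{3.5}$$
Then
$$\dot G(t_0)=g(\mathbf y). \tag{3.6}$$
Indeed, the terms containing $\dot y_i(t_0)$ cancel by (3.1). The boundary terms of the partial sums tend to zero, because $d\tau$ vanishes at the diameter.

Now choose rotations $\rho_t$, smooth in $t$, with $\rho_{t_0}=\mathrm{Id}$ and $\rho_ta\in Z_t$. Then $\rho_t\mathbf x$ is a connection of $h_t$. For this family, $G(t)=-\mathcal A_t(\rho_t\mathbf x)/D(t)$ has a maximum at $t_0$. Hence
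$$g(\mathbf x)=0 .$$

*Step 2: transversality.* Apply Proposition 3.4 to $h_{t_0}$ and $\mathbf x$, and add the time-independent polynomial $\lambda_n$ to $h$. We obtain transverse homoclinic orbits $\mathbf x^n$ to $P(t_0)$, converging uniformly to $\mathbf x$. Their tails lie on the local invariant manifolds of $P(t_0)$, so their exponential convergence is uniform in $n$. Let $g_n$ be the value of $g(\mathbf x^n)$ for the table $h+\lambda_n$. By dominated convergence, $g_n\to0$.

*Step 3: creating a strict extremum.* Let $\lambda_*(x)=1-\langle x,a\rangle^2$. For $(t,c)$ near $(t_0,0)$, continue $P$ and $\mathbf x^n$ to the table $h_t+\lambda_n+c\lambda_*$. Let $G_n(t,c)$ be the corresponding sum (3.5). It is smooth by (H1), and $\partial_tG_n(t_0,0)=g_n$ by (3.6).

Since $\lambda_*(\pm a)=0$, the derivative of $L$ with respect to $c$ vanishes at $(t_0,0)$. The argument of Step 1, together with (3.2), gives
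$$B_n:=\partial_cG_n(t_0,0)=\frac1{D(t_0)}\sum_ic_i^n\,\lambda_*(x_i^n).$$
All terms are nonnegative, and $\mathbf x$ has a point different from $\pm a$. Hence $B_n$ is bounded below by a positive constant for large $n$.

Consider the moving table $h+\lambda_n+\chi(t)\lambda_*$, where
$$\chi(t)=\alpha\sin2\pi(t-t_0)+\alpha'\big(1-\cos2\pi(t-t_0)\big),\qquad\alpha=-\frac{g_n}{2\pi B_n}.$$
The last term does not change the frozen table at time $t_0$, and $\alpha\to0$ as $n\to\infty$. The function $G(t)=G_n(t,\chi(t))$ satisfies $\dot G(t_0)=0$. Its second derivative at $t_0$ is an affine function of $\alpha'$ with slope $4\pi^2B_n\neq0$.

Fix $n$ large and $\alpha'$ small with $\ddot G(t_0)\ne0$. Fix also a small compact interval $I$, centered at $t_0$, over which the transverse homoclinic orbit persists. Then $G$ is not monotone on $I$.

*Step 4: the two routes.* The homoclinic orbit $(z_i)$ in $M$ has $a_+=-a_-$. So for large $k$ the points $z_{-k}$ and $z_{k+1}$ are near the same point of $P(t)$. By (H3) we obtain a saddle $Q_k$ over $I$, of period $2k+1$, joined to $P$ by transverse orbits in both directions.

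The total length of $Q_k(t)$ is $(2k+1)L(t)+L(t)G(t)+o(1)$, uniformly on $I$. Therefore
$$\log\frac{L_{Q_k}(t)}{L(t)}=\frac{G(t)+o(1)}{2k+1}.$$

For $s<s'$ in $I$, consider the route that follows $P$ on $[t_0-\frac12,s]$, then $Q_k$ on $[s,s']$, and then $P$ on $[s',t_0+\frac12]$. Its gain is
$$\frac{G(s)-G(s')+o(1)}{2k+1}.$$
Since $G$ is not monotone, both signs occur for large $k$. These routes have the same base, so the perturbed table belongs to $\mathcal V$. This completes the proof of Theorem 2.6. ∎

## 4. Generic diameters. Proof of Proposition 3.1

Let $\mathcal P_N$ be the space of polynomials of degree at most $N$. By Hermite interpolation and symmetrization, we can choose $N$ with the following property. At any three points $(t,x_1),(t,x_2),(t,x_3)$ with $x_i\neq\pm x_j$ for $i\neq j$, the function $\lambda(t,x)+\lambda(t,-x)$ takes arbitrary $3$-jets as $\lambda$ ranges over $\mathcal P_N$.

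Let $w$ be the width of $h+\lambda$. Regularity can fail in three ways.

1. *Some maximum is degenerate.* Then there are $t$, $x$ and a unit vector $\xi\in T_x\mathbb S$ such that
$$\nabla w=0,\qquad\nabla^2w\,\xi=0,\qquad\frac{d^3}{ds^3}w(t,\exp_xs\xi)\Big|_{s=0}=0.$$
The last equation holds because the point is a maximum. These are $2d-1$ conditions, and $(t,x,\xi)$ ranges over a manifold of dimension $2d-2$.
2. *There are at least three diameters.* Then $\nabla w$ vanishes at $x_1,x_2,x_3$, and the three values of $w$ agree. These are $3(d-1)+2$ conditions, and $(t,x_1,x_2,x_3)$ ranges over a manifold of dimension $3(d-1)+1$.
3. *Condition (3.3) fails.* Then $\nabla w$ vanishes at $x_1,x_2$, and both $w$ and $\partial_tw$ agree at these points. These are $2(d-1)+2$ conditions, on a manifold of dimension $2(d-1)+1$.

In each case the conditions are affine in $\lambda$, and they are independent by the choice of $N$. So the solutions, with $\lambda$ included among the unknowns, form a manifold of dimension $\dim\mathcal P_N-1$. Its projection to $\mathcal P_N$ has measure zero. Thus $h+\lambda$ is regular for almost every small $\lambda\in\mathcal P_N$. ∎

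## 5. Minimal connections. Proof of Lemma 3.2 and Proposition 3.3

### 5.1. Proof of Lemma 3.2

Write $\gamma(x)-\gamma(x')=\tau(x,x')\,\omega$ with $\omega\in\mathbb S$. Then
$$D-\tau(x,x')=\big[D-w(\omega)\big]+\big[h(\omega)-\langle\gamma(x),\omega\rangle\big]+\big[h(-\omega)-\langle\gamma(x'),-\omega\rangle\big].$$
The first bracket is at least a constant times $\operatorname{dist}(\omega,Z)^2$, because the maxima are nondegenerate. The other two are at least a constant times $|x-\omega|^2$ and $|x'+\omega|^2$, because the curvature is positive. This gives the lower bound in (3.4). The upper bound holds because $D-\tau$ is smooth near $\mathcal Z$ and has a zero minimum there.

By (3.4), the Hessian of $\mathcal A$ along a diameter is bounded below by a positive multiple of the squared $\ell^2$ norm. Suppose that the diameter had a multiplier of modulus one. Then there would be a nonzero complex Jacobi field with $|\xi_{i+2}|=|\xi_i|$. Truncate it to $|i|\le n$. The truncated field has squared norm of order $n$, while the Hessian evaluated on it stays bounded, since only the two ends contribute. This is a contradiction. ∎

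### 5.2. Proof of Proposition 3.3

*Items 1 and 2.* Connections exist: it suffices to concatenate two alternating sequences. Take a minimizing sequence $\mathbf x^n$. For item 2, take a minimizing sequence $(t_n,\mathbf x^n)$ with $t_n\to t_0$, and put $Z=Z_{t_0}$. Note that $Z_{t_n}\to Z$, since $\Sigma=\emptyset$.

Put $y_i^n=(-1)^ix_i^n$, and fix small balls with disjoint closures around the points of $Z$. Call an index $i$ *calm* if $y_i^n$ and $y_{i+1}^n$ lie in the same ball. For large $n$, each index that is not calm contributes at least a fixed positive amount to the action. So the number of such indices is bounded.

After passing to a subsequence, these indices split into a fixed number of groups. Each group has bounded diameter, and the distances between groups tend to infinity. Before the first group, between consecutive groups, and after the last group, $y_i^n$ stays in a single ball.

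List the centers of these balls in order. The first and the last are inequivalent, so two consecutive centers are inequivalent. Shift the indices by an even integer so that the group between these two centers stays bounded, and pass to a pointwise limit $\mathbf x$. By Fatou's lemma, the functional being minimized takes at $\mathbf x$ a value at most its infimum. In particular $\mathbf x$ has finite action. Its limits $a_\pm$ are the two chosen centers, so it is a connection, and hence a minimizer.

The reversal $x_i\mapsto x_{-i}$ preserves the action and exchanges $a_-$ and $a_+$. This allows us to prescribe the initial diameter.

*Item 3.* Changing finitely many entries of a connection gives a connection. Suppose that $x_i=x_{i+1}$. Moving $x_{i+1}$ to a point different from $x_i$ and $x_{i+2}$ strictly increases the length, by the triangle inequality and strict convexity. This contradicts minimality. Hence consecutive points are distinct, and a minimal connection is a critical sequence, that is, an orbit.

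Now suppose that $x_i=x_j$ with $i<j$. Reverse the order of the entries between $i$ and $j$. The new sequence has the same action and the same tails, so it is also a minimal connection, and hence an orbit. It agrees with $\mathbf x$ at all indices $k\le i$, so it equals $\mathbf x$.

Thus $x_k=x_{i+j-k}$ for $i\le k\le j$. Both sides are orbits, so the identity holds for all $k\in\mathbb Z$. If $i+j$ is odd, two consecutive points coincide, which is impossible. If $i+j$ is even, then $a_+=a_-$, which is impossible for a connection. ∎

## 6. Compactly supported perturbations and surjectivity. Proof of Proposition 3.4

### 6.1. Reduction to finite dimensions

Use exponential coordinates at the points $x_i$ to identify the sequences near $\mathbf x$ with a neighborhood of zero in $\ell^2=\bigoplus_iT_{x_i}\mathbb S$. Let $\mathcal X$ be the space of smooth functions on $\mathbb S$ whose $2$-jets vanish on $Z$.

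For small $\lambda\in\mathcal X$, let $\mathcal A_\lambda$ be the action of the table $h+\lambda$, defined with the same constant $D$. Its summands vanish to second order on $\mathcal Z$, and the chords of $\mathbf x$ have lengths bounded below. Hence $\mathcal A_\lambda$ is a smooth function on a neighborhood of zero in $\ell^2$. It is jointly smooth when $\lambda$ ranges over a finite-dimensional subspace of $\mathcal X$.

A critical point of $\mathcal A_\lambda$ is an orbit with limits $a_\pm$. The kernel of the Hessian at that point consists of the square-summable Jacobi fields. These correspond to the vectors tangent to both the unstable and the stable manifold. So the orbit is transverse exactly when this kernel is trivial.

Let $H\geq0$ be the Hessian of $\mathcal A_0$ at $\mathbf x$. By (3.4), the summands of the action have uniformly positive definite Hessians for large $|i|$. So $H$ is the sum of a positive invertible operator and an operator of finite rank. Its kernel $K$ is therefore finite-dimensional, and $H$ is invertible on $K^\perp$. If $K=0$ there is nothing to prove.

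By the implicit function theorem, for small $\xi\in K$ and small $\lambda$ there is a unique small $X(\xi,\lambda)\in\xi+K^\perp$ at which the gradient of $\mathcal A_\lambda$ belongs to $K$. Put
$$\Phi(\xi,\lambda)=\mathcal A_\lambda(X(\xi,\lambda)).$$
Critical points of $\Phi(\cdot,\lambda)$ give critical points of $\mathcal A_\lambda$, and nondegeneracy is preserved.

Write $X(\xi)=X(\xi,0)$. Its derivative at zero is the inclusion of $K$ in $\ell^2$. The function $\Phi(\cdot,0)$ has a minimum at zero with vanishing Hessian, so its third derivative also vanishes there. Consequently
$$\|\nabla\mathcal A_0(X(\xi))\|=|\nabla_\xi\Phi(\xi,0)|=O(|\xi|^3). \tag{6.1}$$

Define the splitting map
$$\Psi(\lambda)=\big(d_\xi\Phi(0,\lambda),\,d^2_\xi\Phi(0,\lambda)\big)\in K^*\times\operatorname{Sym}^2K^* .$$
It satisfies $\Psi(0)=0$. The derivative of $X$ in $\lambda$ lies in $K^\perp$, and so it does not contribute to $\partial_\lambda\Phi$. By (3.2), $d\Psi(0)\lambda$ is therefore the pair of first and second derivatives at $\xi=0$ of the function
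$$\mathcal M_\lambda(\xi)=-\sum_i\big\langle\gamma_\lambda(X_i(\xi)),\ \omega_{i-1}(\xi)-\omega_i(\xi)\big\rangle. \tag{6.2}$$
Here $\omega_i(\xi)$ are the chord directions of $X(\xi)$.

For $\lambda\in\mathcal X$ and $j=0,1,2$, we have
$$|d^j\gamma_\lambda(x)|\le C\|\lambda\|_{C^3}\operatorname{dist}(x,Z)^{2-j}.$$
The sequence $\operatorname{dist}(x_i,Z)$ is square-summable. Hence $d\Psi(0)$ is a linear map on $\mathcal X$ that is continuous for the $C^3$ norm.

### 6.2. Surjectivity

By Proposition 3.3, the points $x_i$ are distinct, and they accumulate only on $Z$. After an even shift of the indices, we may assume that some neighborhood $U$ of $x_0$ has closure disjoint from $Z$ and from all $x_i$, $i\ne0$. Thus $x_0$ is one-fibered in the sense of [BFLS].

**Lemma 6.1.** *The map $K\to T_{x_0}\mathbb S$, $\xi\mapsto\xi_0$, is injective.*

*Proof.* Let $\xi\in K$ with $\xi_0=0$. Write $\xi=\xi^-+\xi^+$, where the two parts are supported on $i<0$ and $i>0$. The Hessian couples only adjacent indices, so
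$$0=H(\xi,\xi)=H(\xi^-,\xi^-)+H(\xi^+,\xi^+).$$
Since $H\geq0$, both parts lie in $K$. They are Jacobi fields that vanish at two consecutive indices, so they are zero. ∎

**Lemma 6.2.** *The restriction of $d\Psi(0)$ to smooth functions compactly supported in $U$ is surjective.*

*Proof.* For such $\lambda$ and small $\xi$, only the term $i=0$ survives in (6.2). By (6.1), the component of $\omega_{-1}(\xi)-\omega_0(\xi)$ orthogonal to $X_0(\xi)$ is $O(|\xi|^3)$. Therefore
$$\mathcal M_\lambda(\xi)=-c(\xi)\,\lambda(X_0(\xi))+O(|\xi|^3),\qquad c(\xi)=\big\langle X_0(\xi),\,\omega_{-1}(\xi)-\omega_0(\xi)\big\rangle.$$
The function $c$ is smooth, positive and independent of $\lambda$. By Lemma 6.1, the map $\xi\mapsto X_0(\xi)$ is an immersion at zero. So $\lambda\circ X_0$ can be given any $2$-jet at zero, and hence so can $\mathcal M_\lambda$. ∎

### 6.3. End of the proof

Choose finitely many functions as in Lemma 6.2 whose images under $d\Psi(0)$ form a basis. Approximate them in $C^3$ by polynomials. Then subtract small interpolating polynomials, so that the $2$-jets of the approximations vanish on the finite set $Z$.

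By the $C^3$ continuity of $d\Psi(0)$, the images of these polynomials still form a basis. Let $E$ be their span. Then $\Psi|_E$ is a local diffeomorphism at zero. For large $n$, put
$$\lambda_n=(\Psi|_E)^{-1}\big(0,\ n^{-1}\langle\cdot,\cdot\rangle\big).$$
Then $\lambda_n\to0$, and zero is a nondegenerate critical point of $\Phi(\cdot,\lambda_n)$. The orbit $\mathbf x^n=X(0,\lambda_n)$ is transverse, and it converges to $\mathbf x$ in $\ell^2$. ∎

## 7. Following a route. Proof of Theorem 2.5

### 7.1. The collision map at high speed

A state $(z,t,\sigma)$, with $z=(x,\omega)\in M$, describes a particle leaving $\gamma_t(x)$ at time $t$ with velocity $e^\sigma\omega$. Put $\varepsilon=e^{-\sigma}$, and let $z$ range over a compact subset of $M$.

The length $\ell$ of the next flight solves $\gamma_t(x)+\ell\omega\in\partial\Omega_{t+\varepsilon\ell}$. At $\varepsilon=0$ the chord is transverse to the wall at both ends, and it lies inside the table between them. Hence, for small $\varepsilon$, the next collision is well defined and depends smoothly on $(z,t,\varepsilon)$.

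By (2.1) and (2.2), the next state $F(z,t,\sigma)=(z',t',\sigma')$ satisfies
$$z'=f_t(z)+O(\varepsilon),\qquad t'=t+\varepsilon\,\tau_t(z)+O(\varepsilon^2),\qquad\sigma'=\sigma-\varepsilon\,k_t(f_t(z))+O(\varepsilon^2). \tag{7.1}$$
Here $\tau_t(z)$ is the length of the frozen chord, and
$$k_t(x,\omega)=2|\langle x,\omega\rangle|\,\partial_th(t,x).$$
Each remainder is the indicated power of $\varepsilon$ times a smooth function of $(z,t,\varepsilon)$. In particular, $F$ is $O(\varepsilon)$-close in $C^1$ to $(z,t,\sigma)\mapsto(f_t(z),t,\sigma)$.

**Lemma 7.1.** *Let $P$ be a saddle of period $n$. Suppose that $n$ consecutive states, the first at time $t$, follow the points of $P(t)$ in order within a small distance $\delta$, and that $\varepsilon\le\delta$. Then the increments over these $n$ flights satisfy*
$$\big|\Delta\big(\sigma+\log L_P(t)\big)\big|\le C\delta\,\Delta t,$$
*where $C$ depends only on $h$ and $P$.*

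*Proof.* The sum of $\tau_t$ over $P(t)$ is $nL_P(t)$. By (3.2), the sum of $k_t$ over $P(t)$ is $n\dot L_P(t)$. So (7.1) gives
$$\Delta t=\varepsilon\big(nL_P+O(\delta)\big),\qquad\Delta\sigma=-\varepsilon\big(n\dot L_P+O(\delta)\big).$$
The leading terms cancel in $\Delta(\sigma+\log L_P)$, and $\Delta t$ is comparable to $\varepsilon$. ∎

### 7.2. Unstable discs

Let $h\in\mathcal V$, and fix two routes with a common base and gains $\mathcal G_-<0<\mathcal G_+$. By (H1) there is $\varrho>0$ such that:

- each saddle of the routes extends to the closed $\varrho$-neighborhood of its interval;
- each transverse orbit of the routes extends to the times within $\varrho$ of its switching time.

Let $\Lambda\subset M\times\mathbb T$ be the union of all these orbits. It is compact and invariant under $F_0(z,t)=(f_t(z),t)$. By (H2) it is hyperbolic along $M$. So there are a continuous invariant splitting $E^{\mathrm u}\oplus E^{\mathrm s}$ and adapted norms with
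$$\|Df_t|_{E^{\mathrm s}}\|<\theta,\qquad\|Df_t^{-1}|_{E^{\mathrm u}}\|<\theta,\qquad\theta<1 .$$
We use the maximum of the two norms on the direct sum.

Let $\delta,\eta>0$. A *disc at* $p=(z,t)\in\Lambda$ is a set of states of the form
$$\Delta=\big\{\big(\exp_z(u+S(u)),\,T(u),\,\sigma(u)\big):\ u\in E^{\mathrm u}_p,\ |u|\le\delta\big\},$$
where $S$ takes values in $E^{\mathrm s}_p$ and
$$|S|\le\delta,\qquad\operatorname{Lip}S\le1,\qquad\operatorname{Lip}(T,\sigma)\le\eta,\qquad|T-t|\le\eta .$$

**Lemma 7.2.** *For every sufficiently small $\delta$ there is $\zeta>0$ such that, for each $0<\eta\le\zeta$, there is $\sigma_0$ with the following property. Let $\Delta$ be a disc at $p$ on which $\sigma\geq\sigma_0$. Let $p'\in\Lambda$ have time coordinate $T(0)$, and suppose that $\operatorname{dist}(p',F_0(p))\le\zeta$. Then $F(\Delta)$ contains a disc at $p'$.*

*Proof.* Fix $\nu>0$ with $\theta+\nu<1$. Then $\mu=\theta^{-1}-\nu>1$. In the charts at $p$ and $p'$, the $M$-component of $F$ along $\Delta$ has the form
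$$u\longmapsto(u',S')=\big(Au,\,BS(u)\big)+N(u).$$
Here $A$ and $B$ are linear maps close to the two blocks of $Df_t$, with $\|A^{-1}\|,\|B\|\le\theta$.

Choose $\delta$ small, then $\zeta\ll\delta$, and then $\sigma_0$ large. By (7.1) and the uniform continuity of the splitting, $N$ is $\nu$-Lipschitz and $|N|\le\nu\delta$.

It follows that $u\mapsto u'$ expands distances by at least $\mu$. Its image covers the ball of radius $\delta$, because for $|u'|\le\delta$ the map $u\mapsto A^{-1}(u'-N^{\mathrm u}(u))$ is a contraction of that ball into itself. So $F(\Delta)$ contains a graph over the ball. On this graph, $|S'|\le(\theta+\nu)\delta\le\delta$ and $\operatorname{Lip}S'\le(\theta+\nu)/\mu\le1$.

By (7.1), the new slow coordinates satisfy
$$\operatorname{Lip}(T',\sigma')\le\frac{\eta+Ce^{-\sigma_0}}{\mu},\qquad|T'-T(0)|\le\eta\delta+Ce^{-\sigma_0}.$$
Both quantities are at most $\eta$ when $\sigma_0$ is large. ∎

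### 7.3. The itinerary

Put $\kappa=\frac12\min(\mathcal G_+,|\mathcal G_-|)$. We choose the remaining constants in the following order.

1. Take $\delta$ small compared with $\kappa$, with $\varrho$, and with the intervals of the routes. Take $\zeta$ from Lemma 7.2.
2. For each transverse orbit of the routes, keep a finite segment whose two ends are within $\zeta/3$ of the corresponding saddles, for all the times considered.

   A *label* is a point of a saddle or of one of these segments, regarded as a continuous function of time. There are finitely many labels. A *switch* consists of waiting on a saddle until the appropriate point, jumping to the segment, following it, and jumping to the next saddle. It takes a bounded number of steps. Let $n_1$ bound this number and the periods of all the saddles.
3. Take $\eta\le\zeta/3$ with $(2n_1+3)\eta\le\delta$. Take it also so small that each label moves by at most $\zeta/3$ when the time changes by at most $\eta$.
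4. Take $\sigma_0$ from Lemma 7.2, and increase it so that $n_1e^{-\sigma_0}\le\delta$.

Let $\varphi\geq\varphi_0$ be $\kappa$-Lipschitz, where $\varphi_0$ is chosen below. Shift the base time by an integer so that $s_0\le-1$, and extend $\varphi$ to negative times as a constant.

We construct discs $\Delta_i$ at points $p_i$ with time coordinates $\bar t_i$, such that $F(\Delta_i)\supset\Delta_{i+1}$. Start at a point of the base orbit, with $S=0$, $T=s_0$ and $\sigma=\varphi(s_0)$. Given $\Delta_i$, put $\bar t_{i+1}=T_i(0)$, and let $p_{i+1}$ be the next label evaluated at time $\bar t_{i+1}$. Then $|\bar t_{i+1}-\bar t_i|\le\eta$, and so $\operatorname{dist}(p_{i+1},F_0(p_i))\le\zeta$. Thus Lemma 7.2 provides $\Delta_{i+1}$, as long as $\sigma\geq\sigma_0$ on $\Delta_i$.

The labels are chosen as follows. Period number $k\geq0$ begins at the first index with $\bar t_i\geq s_0+k$. Let $\sigma^{(k)}$ be the value of $\sigma$ at the center of that disc. During this period we use the route with positive gain if $\sigma^{(k)}\le\varphi(s_0+k)$, and the other route otherwise.

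We follow the saddle $P_j$ of the chosen route until the first index with $\bar t_i\geq s_j+k$. If $j<m$, we then switch to $P_{j+1}$. If $j=m$, the next period begins. No switch is needed then, because the routes have the same base.

Every point of $\Delta_i$ is the last state of a true orbit segment through $\Delta_0,\dots,\Delta_i$. The collision times of this segment increase, and each is within $\eta$ of the corresponding $\bar t$. Hence each switch takes place within $\delta$ of its prescribed time, and all labels are evaluated at times where they are defined.

### 7.4. The energy estimate

Consider such an orbit segment during period $k$. While it follows a saddle, it stays within $C\delta$ of that saddle, and Lemma 7.1 applies to each complete turn. The switches and the incomplete turns change $\sigma$ by at most $Cn_1e^{-\sigma_0}\le C\delta$ in total. Also, $\sigma$ varies by at most $\eta$ on each disc.

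Summing these estimates and using (2.3), we find that during the period
$$|\sigma-\sigma^{(k)}|\le C_0, \tag{7.2}$$
and that at its end
$$\sigma^{(k+1)}-\sigma^{(k)}=\mathcal G_\pm+O(\delta). \tag{7.3}$$
The constant $C_0$ and the constant in $O(\delta)$ depend only on $h$ and the routes. We may therefore assume that the error in (7.3) is at most $\kappa$.

By (7.1) and (7.2), the flight times are bounded below during a period. So each period ends after finitely many steps.

By our choice of route, $\sigma^{(k)}$ moves in the direction of $\varphi(s_0+k)$. It moves by at least $\kappa$ and by at most $\max|\mathcal G_\pm|+\kappa$. Meanwhile, $\varphi$ changes by at most $\kappa$. By induction,
$$|\sigma^{(k)}-\varphi(s_0+k)|\le\max|\mathcal G_\pm|+2\kappa .$$
Together with (7.2), this gives $|\sigma-\varphi(T)|\le C_1$ on every disc constructed, with $C_1$ independent of $\sigma_0$ and $\varphi$. Take $\varphi_0=\sigma_0+C_1$. Then $\sigma\geq\sigma_0$ on every disc, and the construction never stops.

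The sets
$$\{y\in\Delta_0:\ F^i(y)\in\Delta_i\ \text{ for all }i\le n\}$$
are nonempty, compact and nested. A point of their intersection defines a trajectory for all $t\geq0$. Its speed is constant between collisions, and its flight times are bounded. Hence it satisfies $\big|\log|v(t)|-\varphi(t)\big|\le C$ for all $t\geq0$. ∎

## 8. The upper bound. Proof of Proposition 2.3

Choose a smooth periodic curve $o(t)$ in the interior of $\Omega_t$, for instance the Steiner point. Put
$$\varrho_0=\min_{t,x}\big(h(t,x)-\langle o(t),x\rangle\big)>0,\qquad U=\max|\partial_th|,$$
and consider
$$\mathcal E=\tfrac12|v|^2+\frac U{\varrho_0}\langle q-o(t),v\rangle+C_2 .$$
For large $C_2$, this function is comparable to $1+|v|^2$.

At a collision, let $b=\langle v^-,x\rangle-u>0$. By (2.1) and (2.2), the jump of $\mathcal E$ is
$$-2bu-2b\,\frac U{\varrho_0}\langle q-o,x\rangle\le-2b(u+U)\le0 .$$
Between collisions,
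$$\dot{\mathcal E}=\frac U{\varrho_0}\big(|v|^2-\langle\dot o,v\rangle\big)\le C\mathcal E.$$
Gronwall's inequality completes the proof. ∎
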